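\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,lmodern}
\usepackage[margin=1.1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}
\newtheorem{Theoremx}{Theorem}
\renewcommand{\theTheoremx}{\Alph{Theoremx}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{question}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Spec}{\operatorname{Spec}}
\newcommand{\Proj}{\operatorname{Proj}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\ord}{\operatorname{ord}}
\newcommand{\row}{\operatorname{row}}
\newcommand{\e}{\operatorname{e_{HK}}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fm}{\mathfrak{m}}
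\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hS}{\widehat{S}}
\newcommand{\hV}{\widehat{V}}
\newcommand{\hK}{\widehat{K}}
\newcommand{\hP}{\widehat{P}}

\begin{document}
\title{Weak $F$-regularity does not localize}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Over every field of prime characteristic we construct a $4$-dimensional local ring, essentially of finite type, which is weakly $F$-regular but not $F$-regular. This disproves the weak implies strong conjecture in the smallest possible dimension. We also obtain a non-excellent $F$-regular local ring which is not strongly $F$-regular, a $3$-dimensional splinter which is not weakly $F$-regular, and a local ring whose $F$-signature is not a relative Hilbert-Kunz multiplicity.
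\end{abstract}

\maketitle

\section{Introduction}

Let $A$ be a Noetherian domain of prime characteristic $p>0$, and let $q=p^e$ denote a varying power of $p$. For an ideal $I\subseteq A$ write $I^{[q]}$ for the ideal generated by the $q$th powers of its elements. Following Hochster and Huneke \cite{HH90}, an element $u$ belongs to the tight closure $I^*$ when some nonzero $c\in A$ satisfies $cu^q\in I^{[q]}$ for all large $q$. Brenner and Monsky showed, with a hypersurface of characteristic $2$, that this operation need not commute with localization \cite{BM10}. Their example does not decide whether a ring in which tight closure is trivial can have a localization in which it is not.

That problem is part of the comparison of three classes of rings. One calls $A$ \emph{weakly $F$-regular} if $I^*=I$ for all ideals $I$, and \emph{$F$-regular} if the same holds in all localizations of $A$. One calls $A$ \emph{strongly $F$-regular} if every nonzero $c\in A$ admits an $e$ for which the map $A\to F^e_*A$, $1\mapsto F^e_*c$, is pure. There are implications
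\[
\text{strongly $F$-regular}\ \Longrightarrow\ \text{$F$-regular}\ \Longrightarrow\ \text{weakly $F$-regular},
\]
and the \emph{weak implies strong conjecture}, which grew out of \cite{HH89,HH90}, predicts that the three classes coincide. Our main result is that the conjecture is false.

\begin{Theoremx}\label{thmA}
Let $k$ be any field of prime characteristic and let $n\geq 4$. There is a local domain of Krull dimension $n$, essentially of finite type over $k$ and with residue field $k$, which is weakly $F$-regular but is neither $F$-regular nor strongly $F$-regular. Its completion has the same three properties.
\end{Theoremx}

The $4$-dimensional example is given by the same formulas in every characteristic. Let $V=k[t]_{(t)}$, let $\rho$ be the $V$-algebra automorphism of $V[x^{\pm1},y^{\pm1}]$ of order four with $\rho(x)=y$ and $\rho(y)=x^{-1}$, and put
\[
\xi=x^{-1}y^2(x-t)^2,\qquad \eta=x^{-2}(x-t)^2(y-t)^2.
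\]
Consider the $V$-algebra on seventeen generators
\begin{equation}\label{eq:S}
S=V\big[\,x^iy^jz,\ \rho^\nu(\xi)z,\ \rho^\nu(\eta)z\ \big|\ -1\leq i,j\leq 1,\ 0\leq \nu\leq 3\,\big]\subseteq V[x^{\pm1},y^{\pm1},z].
\end{equation}
It is graded by the degree in $z$, with irrelevant ideal $S_+$. Throughout the paper $(R,\fm)$ is the localization of $S$ at $tS+S_+$, and $P=S_+R$. We prove that $R$ is weakly $F$-regular and that $R_P$ is not.

The conjecture had been confirmed in many cases, and these results show how little room there is for a counterexample. We list them without their mild finiteness assumptions.
\begin{enumerate}
\item It holds for Gorenstein rings \cite{HH89}, for rings of dimension at most $3$ by a theorem of Williams \cite{Wil95}, and for rings with $\Q$-Gorenstein punctured spectrum by a theorem of MacCrimmon \cite{Mac96}. Thus the range of dimensions in Theorem~\ref{thmA} is optimal.
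\item Lyubeznik and Smith proved it for $\N$-graded rings over a field \cite{LS99}. Our ring $S$ is standard graded over a discrete valuation ring.
\item By results of Murthy and of Hochster and Huneke, a weakly $F$-regular algebra of finite type over a field of infinite transcendence degree over $\mathbb{F}_p$ is $F$-regular \cite[Theorem~8.1]{HH94a}. Theorem~\ref{thmA} shows that this fails for algebras essentially of finite type.
\item Aberbach and Polstra proved that an $F$-regular local ring of dimension at most $4$, essentially of finite type over a field of characteristic $p>5$, is strongly $F$-regular \cite[Theorem~A]{AP}. They left open whether weak $F$-regularity suffices. By Theorem~\ref{thmA} it does not.
\item Singh proved the conjecture for rings with Noetherian anti-canonical algebra, see \cite{CEMS18}. Aberbach, Huneke, and Polstra showed that it is enough for this algebra to be Noetherian on the punctured spectrum \cite[Theorem~B]{AHP}.
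\end{enumerate}

Theorem~\ref{thmA} separates the second and third of the three classes. Combining the example with a theorem of Chatlos, Simanek, Watson, and Wu on formal fibers \cite{CSWW}, we also separate the first and second.

\begin{Theoremx}\label{thmB}
In every prime characteristic there is a Noetherian local domain of Krull dimension $4$ which is $F$-regular but not strongly $F$-regular.
\end{Theoremx}

So the three notions are pairwise distinct, and the finiteness hypothesis in \cite[Theorem~A]{AP} cannot be dropped either. The rings of Theorem~\ref{thmB} are not excellent. We do not settle whether excellent $F$-regular rings are strongly $F$-regular; see Section~\ref{sec:questions}.

Several other problems are tied to the weak implies strong conjecture. One is the equality of the test ideal and the finitistic test ideal. Another, raised by Watanabe and Yoshida \cite{WY04}, is whether the $F$-signature $s(A)$ of a local ring is the least difference $\e(I)-\e(J)$ of Hilbert-Kunz multiplicities of ideals $I\subsetneq J$ of finite colength. Polstra and Tucker proved that it is the infimum of these differences \cite[Theorem~A]{PT18}. A third is whether \emph{splinters}, the domains which split from all of their module-finite extensions, are $F$-regular. Singh proved this for $\Q$-Gorenstein rings \cite{Sin99}. All three problems have negative answers.

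\begin{Theoremx}\label{thmC}
Suppose that $k$ is $F$-finite, and let $R$ and $P$ be as above.
\begin{enumerate}
\item The test ideal and the finitistic test ideal of $\hR$ are different.
\item For all $\fm$-primary ideals $I\subsetneq J$ one has $\e(I)-\e(J)>0=s(R)$.
\item The $3$-dimensional ring $R_P$ is a splinter which is not weakly $F$-regular.
\end{enumerate}
\end{Theoremx}

The example was found from the following picture, which the proofs do not rely on. As in \cite{BM10}, we compare the generic and special members of a one-parameter family of graded rings. The generic fiber of $\Proj(S)$ is a rational surface with an anti-canonical cycle of four rational curves. The normal bundle of the cycle has degree zero on each component, and its gluing parameter is a nonzero power of $t$. Over $\mathbb{C}$, Ueda \cite{Ued91} and Koike \cite{Koi17} studied cycles whose gluing parameter does not have absolute value one, and found strongly plurisubharmonic functions which tend to infinity along the cycle. This suggests that the complement of our cycle carries many $t$-adic analytic functions, although it has few algebraic ones. We construct such functions directly, by a simultaneous Weierstrass division in four directions. Multiplying by one of them and applying the monomial Frobenius splitting gives a splitting of $R$ modulo any prescribed power of $\fm$, which is all that weak $F$-regularity requires.

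Section~\ref{sec:background} collects preliminary material and describes $S$ by vanishing conditions. The analytic functions are constructed in Section~\ref{sec:series}. Theorems~\ref{thmA} and~\ref{thmB} are proved in Section~\ref{sec:main}, and Theorem~\ref{thmC} in Section~\ref{sec:consequences}. Section~\ref{sec:questions} records what remains open.

\section{Background and preliminary results}\label{sec:background}

\subsection{Tight closure}
We use the following standard facts.

\begin{lemma}\label{lem:facts}
Let $A$ be a Noetherian domain of prime characteristic.
\begin{enumerate}
\item If $A$ is local and all ideals primary to the maximal ideal are tightly closed, then $A$ is weakly $F$-regular.
\item If $A_\fp$ is weakly $F$-regular for every prime $\fp$, then $A$ is $F$-regular.
\item If $A\to A'$ is faithfully flat and $A'$ is a weakly $F$-regular domain, then $A$ is weakly $F$-regular.
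\item If $A$ is complete local and weakly $F$-regular, then $A$ is normal and Cohen-Macaulay, and $A_Q$ is weakly $F$-regular for every prime $Q$ such that $A_Q$ is Gorenstein.
\end{enumerate}
\end{lemma}

\begin{proof}
In a local ring every proper ideal is an intersection of ideals primary to the maximal ideal, which gives (1). Statements (2) and (3) follow from the containment $I^*A'\subseteq (IA')^*$, valid for any inclusion of Noetherian domains $A\subseteq A'$. In (4) the ring $A$ is $F$-rational and a homomorphic image of a regular ring. Such a ring is normal and Cohen-Macaulay, its localizations are $F$-rational, and Gorenstein $F$-rational rings are $F$-regular \cite[Theorem~4.2 and Corollary~4.7]{HH94a}.
\end{proof}

\subsection{Laurent series and their levels}
Fix a field $k$ of characteristic $p>0$. Put $V=k[t]_{(t)}$, $K=k(t)$, $\hV=k[[t]]$, and $\hK=k((t))$, and let $v$ be the $t$-adic valuation. For $\alpha=(i,j)\in\Z^2$ put $\|\alpha\|=\max\{|i|,|j|\}$, and let
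\[
\square_m=\{\alpha\in\Z^2\mid \|\alpha\|\leq m\}.
\]
The coefficients of a formal sum $f=\sum_{(i,j)\in\Z^2} f_{ij}x^iy^j$ over $\hK$ are written $f_{ij}$ or $f_\alpha$. Its \emph{support} is the set of $\alpha$ with $f_\alpha\neq0$, and its $j$th \emph{row} is $\row_j(f)=\sum_i f_{ij}x^i$. The automorphism $\rho$ acts on formal sums by rotating the exponents, and we also write $\rho(i,j)=(-j,i)$.

We work with the rings of convergent Laurent series
\begin{align*}
\cE&=\Big\{\sum_{i\in\Z}a_ix^i\ \Big|\ a_i\in\hK,\ v(a_i)-|i|\to\infty\text{ as }|i|\to\infty\Big\},\\
\cA&=\Big\{\sum_{(i,j)\in\Z^2}f_{ij}x^iy^j\ \Big|\ f_{ij}\in\hK,\ v(f_{ij})-|i|-|j|\to\infty\text{ as }|i|+|j|\to\infty\Big\}.
\end{align*}
The ring $\cA$ is stable under $\rho$, and the rows of its elements lie in $\cE$. The substitution $x=t(1+\varepsilon)$ is a ring homomorphism $\cE\to\hK[[\varepsilon]]$. For $h=\sum a_ix^i$ the coefficient of $\varepsilon^m$ in the image is
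\[
\partial_m(h)=\sum_{i\in\Z}\binom{i}{m}t^ia_i.
\]
Let $\ord(h)\in\N\cup\{\infty\}$ be the order in $\varepsilon$ of the image of $h$. This is the order of vanishing of $h$ at $x=t$.

\begin{lemma}\label{lem:division}
If $h\in\cE$ and $\ord(h)\geq m\geq 0$, then $h\in(x-t)^m\cE$.
\end{lemma}

\begin{proof}
Since $\ord$ is additive on products and $\ord(x-t)=1$, we may assume that $m=1$. Write $h=\sum a_lx^l$, so that $\sum a_lt^l=0$, and put
\[
b_i=\sum_{l>i}a_lt^{l-i-1}=-\sum_{l\leq i}a_lt^{l-i-1}.
\]
Then $b_{i-1}-tb_i=a_i$. Using the first expression for $i\geq0$ and the second for $i<0$, we find $v(b_i)-|i|\geq \min_{|l|\geq|i|}(v(a_l)-|l|)-1$. Hence $\sum b_ix^i$ lies in $\cE$, and its product with $x-t$ is $h$.
\end{proof}

\begin{definition}\label{def:level}
Let $n\in\Z$. An element $f\in\cA$ \emph{has level $n$} if
\[
\ord\big(\row_j(\rho^\nu f)\big)\geq 2(j-n)\qquad\text{for all }j\in\Z\text{ and }0\leq\nu\leq3.
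\]
\end{definition}

The condition is empty for $j\leq n$. The elements of level $n$ form a $\rho$-stable $\hK$-vector space, which grows with $n$. Since $\row_j(fg)=\sum_l\row_l(f)\row_{j-l}(g)$, the product of a Laurent polynomial of level $m$ and a series of level $n$ has level $m+n$.

For each $q=p^e$ choose an additive map $\kappa_q\colon k\to k$ with $\kappa_q(1)=1$ and $\kappa_q(a^qb)=a\kappa_q(b)$. Such a map exists because $k^q$ is a direct summand of the $k^q$-vector space $k$. Expanding the coefficients of a series in powers of $t$, define
\[
\Phi_q\Big(\sum c_{l,i,j}\,t^lx^iy^j\Big)=\sum\kappa_q(c_{ql,qi,qj})\,t^lx^iy^j\qquad(c_{l,i,j}\in k).
\]

\begin{lemma}\label{lem:Phi}
The additive map $\Phi_q$ preserves $\cE$ and $\cA$. For $f\in\cA$ the following hold:
\begin{enumerate}
\item $v(\Phi_q(f)_\alpha)\geq v(f_{q\alpha})/q$ for all $\alpha\in\Z^2$;
\item $\Phi_q(b^qf)=b\,\Phi_q(f)$ for every Laurent polynomial $b$ over $\hK$;
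\item if $f$ has level $qn$, then $\Phi_q(f)$ has level $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
Statements (1) and (2) are immediate from the definition, and (1) shows that $\cE$ and $\cA$ are preserved. Suppose that $f$ has level $qn$ and let $j>n$. By Lemma~\ref{lem:division} we have $\row_{qj}(f)=(x-t)^{2q(j-n)}h$ with $h\in\cE$. Therefore
\[
\row_j(\Phi_q(f))=\Phi_q(\row_{qj}(f))=(x-t)^{2(j-n)}\Phi_q(h).
\]
As $\Phi_q$ commutes with $\rho$, this proves (3).
\end{proof}

\subsection{The ring and its toric special fiber}
Write the ring \eqref{eq:S} as $S=\bigoplus_{n\geq0}S_nz^n$ with $S_n\subseteq V[x^{\pm1},y^{\pm1}]$. Let $\Delta\subseteq\mathbb{R}^2$ be the octagon cut out by the inequalities $j\leq2$ and $2j-i\leq4$ together with their rotations under $\rho$. Its vertices are the rotations of $(1,2)$ and $(0,2)$, its other lattice points are the nine interior points $\square_1$, and its area is $12$.

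\begin{proposition}\label{prop:S}
The module $S_n$ consists of all Laurent polynomials over $V$ which have level $n$ and are supported in $\square_{2n}$. It is free of rank $12n^2+4n+1$, and
\[
S/tS\cong k[\,x^iy^jz^n\mid n\geq 0,\ (i,j)\in n\Delta\cap\Z^2\,].
\]
\end{proposition}

\begin{proof}
Let $L_n$ be the module described in the statement. The monomials with exponent in $\square_1$ lie in $L_1$. The rotations of $\xi$ and $\eta$ are supported in $\square_2$, and the only ones with a nonzero row of index $2$ are $\xi$, $\eta$, and $\rho^3(\eta)=(1-ty)^2(x-t)^2$. These three are divisible by $(x-t)^2$. Hence $S_1\subseteq L_1$, and taking products gives $S_n\subseteq L_n$.

Let $f\in L_n$. For $j>n$ we have $\row_j(f)\in x^{-2n}(x-t)^{2(j-n)}V[x]$, so the exponents $(i,j)$ which occur in this row modulo $t$ satisfy $2j-i\leq4n$. For $j\leq n$ this inequality holds on all of $\square_{2n}$. Applying the same argument to the rotations of $f$, we see that $f$ modulo $t$ is supported in $n\Delta$.

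On the other hand, $\xi\equiv xy^2$ and $\eta\equiv y^2$ modulo $t$, so the seventeen generators of $S_1$ reduce to the seventeen monomials with exponent in $\Delta$. A lattice polygon has a triangulation by lattice triangles of area $1/2$, so every lattice point of $n\Delta$ is a sum of $n$ lattice points of $\Delta$. Thus $S_n$ and $L_n$ have the same image in $k[x^{\pm1},y^{\pm1}]$, namely the span of the monomials with exponent in $n\Delta$. The kernel of $L_n\to k[x^{\pm1},y^{\pm1}]$ is $tL_n$. Nakayama's lemma now gives $S_n=L_n$, and the description of $S/tS$ follows. The rank is the number of lattice points of $n\Delta$, which Pick's theorem computes.
\end{proof}

In particular $S/tS$ has dimension $3$ and $R$ has dimension $4$. The ring $R_P$ is the localization of the $3$-dimensional standard graded $K$-algebra $S[1/t]$ at its irrelevant ideal.

Put $\hS_n=\hV\otimes_VS_n$. The conditions defining $S_n$ are linear, so by flatness $\hS_n$ consists of the Laurent polynomials over $\hV$ which have level $n$ and are supported in $\square_{2n}$. Since $S$ is generated in degree one, the completion of $R$ is the domain
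\[
\hR=\prod_{n\geq0}\hS_nz^n\subseteq\hV[x^{\pm1},y^{\pm1}][[z]],
\]
and the ideals $\fb_s=t^s\hR+\prod_{n\geq s}\hS_nz^n$ are cofinal with the powers of its maximal ideal. If all coefficients of an element of $\hS_n$ are divisible by $t^s$, then the element lies in $t^s\hS_n$. So there is an inclusion of rings
\begin{equation}\label{eq:inclusion}
\hR/\fb_s\subseteq(\hV/t^s\hV)[x^{\pm1},y^{\pm1},z]/(z^s).
\end{equation}
We write $[f]_n\in\hS_n$ for the coefficient of $z^n$ in $f\in\hR$. The ideal $\hP=P\hR$ is prime, and $\hR/\hP=\hV$.

\begin{lemma}\label{lem:Gorenstein}
If $Q$ is a prime of $\hR$ not containing $\hP$, then $\hR_Q$ is Gorenstein.
\end{lemma}

\begin{proof}
The closed fiber of $\Proj(S)\to\Spec(V)$ is the toric surface of $\Delta$. The edge vectors of $\Delta$ at $(0,2)$ are $(1,0)$ and $(-2,-1)$, so the corresponding chart is an affine plane. At $(1,2)$ they are $(-1,0)$ and $(1,-2)$, and the chart is the hypersurface $ab=c^2$. By symmetry the closed fiber is Gorenstein. Hence $\Proj(S)$ is Gorenstein at the points of this fiber, and by properness it is Gorenstein everywhere. The complement of the zero locus of $S_+$ in $\Spec(S)$ is smooth over $\Proj(S)$, so it is Gorenstein as well. Finally, $S\to\hR$ is flat with regular fibers because $S$ is excellent.
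\end{proof}

\section{Laurent series of negative level}\label{sec:series}

This section proves the following existence theorem.

\begin{theorem}\label{thm:theta}
Let $d\geq0$ and $N\geq2$ be integers, and let $f$ be a Laurent polynomial over $\hK$ supported in $\square_{2d}$. There exist $\theta\in\cA$ and a constant $C\geq0$ such that:
\begin{enumerate}
\item $\theta$ has level $-d$;
\item $\theta_\alpha=f_\alpha$ for all $\alpha\in\square_{2d}$;
\item $v(\theta_\alpha)\geq N\|\alpha\|-C$ for all $\alpha\in\Z^2$.
\end{enumerate}
\end{theorem}

Level $-d$ imposes $2(j+d)$ linear conditions on the $j$th row, and these can be met by changing $2(j+d)$ consecutive coefficients of that row. We choose these coefficients far off center. The regions needed for the four rotations are then disjoint, and they are arranged around $\square_{2d}$ like the blades of a pinwheel. For a suitable norm, a correction in one region causes a strictly smaller error in the other three, so the corrections converge.

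\subsection{The four regions}
Fix $d$ and $N$, and put $D=d+1$ and $M=17DN^2$. For integers $r\geq0$ and $i$ define
\[
a(r)=\sqrt{M^2+r^2/N^2},\qquad \psi(i)=N\sqrt{i^2+(N^2-1)M^2},
\]
\[
W(r)=\{i\in\Z\mid |i+a(r)|\leq r\}.
\]
The set $W(r)$ consists of at least $2r$ consecutive integers. The function $\psi$ is even, and $\psi(i)\geq N|i|$. Put $\delta=(N^2-1)(a(1)-a(0))>0$.

\begin{lemma}\label{lem:windows}
We have $W(r)\subseteq W(r+1)$. If $l\in W(r)$, then
\[
(\psi(i)+i)-(\psi(l)+l)\geq
\begin{cases}
0&\text{for all }i\notin W(r),\\
\delta&\text{for all }i\notin W(r+1).
\end{cases}
\]
\end{lemma}

\begin{proof}
Put $H(r)=(N^2-1)a(r)$. Expanding, and using $N^2(a(r)^2-M^2)=r^2$, gives
\[
\psi(i)^2-(H(r)-i)^2=(N^2-1)\big((i+a(r))^2-r^2\big).
\]
The left side is the product of $\psi(i)+i-H(r)$ and the positive number $\psi(i)-i+H(r)$. Therefore
\[
W(r)=\{i\in\Z\mid\psi(i)+i\leq H(r)\}.
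\]
The function $a$ is convex, so $H(r+1)-H(r)\geq\delta$. All the assertions follow.
\end{proof}

Define subsets $\Omega\subseteq\Omega^+$ of $\Z^2$ by
\[
\Omega=\{(i,j)\mid j>-d,\ i\in W(j+d)\},\qquad
\Omega^+=\{(i,j)\mid j>-d,\ i\in W(j+D)\}.
\]

\begin{lemma}\label{lem:disjoint}
The five sets $\square_{2d}$, $\Omega^+$, $\rho\Omega^+$, $\rho^2\Omega^+$, $\rho^3\Omega^+$ are pairwise disjoint.
\end{lemma}

\begin{proof}
By symmetry it is enough to show that $\Omega^+$ misses $\square_{2d}$, $\rho^2\Omega^+$, and $\rho\Omega^+$. If $(i,j)\in\Omega^+$ and $j\leq2d$, then
\[
i\leq j+D-M\leq 3D-M<-2d.
\]
Hence $\Omega^+$ misses $\square_{2d}$. If $(i,j)$ and $(-i,-j)$ both lay in $\Omega^+$, then $|j|<d$, and the same estimate would make both $i$ and $-i$ negative. Hence $\Omega^+$ misses $\rho^2\Omega^+$.

Suppose that $(i,j)$ and $\rho^{-1}(i,j)=(j,-i)$ both lie in $\Omega^+$. Then $r=D+j$ and $r'=D-i$ are positive, $-i-a(r)\leq r$, and $j+a(r')\leq r'$. The last two inequalities say that
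\[
a(r')-D\leq r'-r\leq a(r)+D.
\]
Since $a(r')\geq M\geq2D$, we get $r'-r\geq a(r')/2>0$ and $0<a(r')-a(r)\leq2D$. It follows that
\[
\frac{a(r')^2}{4N^2}\leq\frac{(r'-r)^2}{N^2}\leq\frac{(r')^2-r^2}{N^2}=a(r')^2-a(r)^2\leq4D\,a(r').
\]
Thus $M\leq a(r')\leq16DN^2$, contrary to the choice of $M$.
\end{proof}

\subsection{Simultaneous division}
For a formal sum $g=\sum g_{ij}x^iy^j$ over $\hK$ put
\[
w(g)=\inf_{i,j}\big(v(g_{ij})-\psi(i)-\psi(j)\big),
\]
and let $\cB$ be the space of all $g$ with $w(g)>-\infty$. It is complete for the non-archimedean norm $2^{-w}$. It contains the Laurent polynomials, and it is contained in $\cA$ because $\psi(i)\geq2|i|$. Since $\psi$ is even, $\rho$ is an isometry of $\cB$.

\begin{lemma}\label{lem:pi}
There is a $\hK$-linear map $\pi\colon\cB\to\cB$ such that for all $g\in\cB$:
\begin{enumerate}
\item $\pi(g)$ is supported in $\Omega$, and $\pi(g)=g$ if $g$ is supported in $\Omega$;
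\item $\ord(\row_j(g-\pi(g)))\geq2(j+d)$ for all $j$;
\item $w(\pi(g))\geq w(g)$, and $w(\pi(g))\geq w(g)+\delta$ if the support of $g$ misses $\Omega^+$.
\end{enumerate}
\end{lemma}

\begin{proof}
We define $\pi(g)$ one row at a time, taking all of its coefficients outside $\Omega$ to be zero. Fix $j>-d$, and put $W=W(j+d)$ and $\mu=|W|\geq2(j+d)$. As $W$ consists of consecutive integers, the powers $(1+\varepsilon)^l$ with $l\in W$ form a $k$-basis of $k[\varepsilon]/(\varepsilon^\mu)$. So for each $i\in\Z$ there are unique $b_{il}\in k$ with $(1+\varepsilon)^i=\sum_{l\in W}b_{il}(1+\varepsilon)^l$ in this ring. Equivalently,
\begin{equation}\label{eq:binomial}
\binom{i}{m}=\sum_{l\in W}b_{il}\binom{l}{m}\quad\text{in }k\qquad(0\leq m<\mu).
\end{equation}
For $l\in W$ define
\[
\pi(g)_{lj}=\sum_{i\in\Z}b_{il}\,t^{i-l}g_{ij}.
\]
The sum converges because $\row_j(g)\in\cE$. If $i\in W$, then $b_{ii}=1$ and $b_{il}=0$ for $l\neq i$, which gives (1). By \eqref{eq:binomial} we have $\partial_m(\row_j(\pi(g)))=\partial_m(\row_j(g))$ for $m<\mu$, which gives (2). Finally,
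\[
v(b_{il}\,t^{i-l}g_{ij})-\psi(l)-\psi(j)\geq w(g)+(\psi(i)+i)-(\psi(l)+l).
\]
A nonzero term of the sum has $i=l$ or $i\notin W$. If the support of $g$ misses $\Omega^+$, then a nonzero term has $i\notin W(j+d+1)$. So (3) follows from Lemma~\ref{lem:windows}, and in particular $\pi(g)\in\cB$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:theta}]
Put $\pi_\nu=\rho^\nu\pi\rho^{-\nu}$ and $\Pi=\pi_0+\pi_1+\pi_2+\pi_3$. Let $\cB'\subseteq\cB$ be the closed subspace of series supported in $\bigcup_\nu\rho^\nu\Omega$. Then $\Pi(\cB)\subseteq\cB'$.

Let $g\in\cB'$, and write $g=\sum_\nu g^{(\nu)}$ with $g^{(\nu)}$ supported in $\rho^\nu\Omega$. Then $w(g^{(\nu)})\geq w(g)$ and $\pi_\nu(g^{(\nu)})=g^{(\nu)}$. For $\nu'\neq\nu$ the support of $g^{(\nu')}$ misses $\rho^\nu\Omega^+$ by Lemma~\ref{lem:disjoint}. Hence Lemma~\ref{lem:pi}(3) gives
\[
w(\Pi(g)-g)=w\Big(\sum_{\nu\neq\nu'}\pi_\nu(g^{(\nu')})\Big)\geq w(g)+\delta.
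\]
So the restriction of $\Pi$ to $\cB'$ is invertible, with inverse $\sum_{m\geq0}(1-\Pi)^m$.

Choose $g\in\cB'$ with $\Pi(g)=\Pi(f)$, and put $\theta=f-g$. The four series $\pi_\nu(\theta)$ have disjoint supports and their sum is zero, so each of them is zero. Lemma~\ref{lem:pi}(2), applied to $\rho^{-\nu}\theta$ for each $\nu$, shows that $\theta$ has level $-d$. The support of $g$ misses $\square_{2d}$, so $\theta$ and $f$ agree there. Lastly $v(\theta_{ij})\geq w(\theta)+N(|i|+|j|)$, which gives (3).
\end{proof}

\section{The three notions of $F$-regularity}\label{sec:main}

We first turn the series of Theorem~\ref{thm:theta} into Frobenius splittings of $\hR$ modulo $\fb_s$, and deduce that $\hR$ is weakly $F$-regular. We then exhibit an ideal of $R_P$ which is not tightly closed. Theorems~\ref{thmA} and~\ref{thmB} follow from these two results.

\subsection{Approximate splittings}
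A series of level $n$ which is very small outside $\square_{2n}$ is close to an element of $\hS_n$. The precise statement is as follows.

\begin{lemma}\label{lem:truncate}
For each $n\geq0$ there is an integer $\gamma_n\geq0$ with the following property. Let $s\geq1$ and $N\geq s+\gamma_n$ be integers, and let $h\in\cA$ be a series of level $n$ with
\begin{equation}\label{eq:decay}
v(h_\alpha)\geq N\max\{\|\alpha\|-2n,\,0\}\qquad\text{for all }\alpha\in\Z^2.
\end{equation}
Then $h$ is congruent modulo $t^s$, coefficient by coefficient, to an element of $\hS_n$.
\end{lemma}

\begin{proof}
For $g\in\cA$ let $\lambda(g)$ be the finite tuple of elements
\[
t^{2n+1}\partial_m(\row_j(\rho^\nu g)),\qquad 0\leq\nu\leq3,\quad n<j\leq2n,\quad 0\leq m<2(j-n).
\]
Let $G$ be the module of Laurent polynomials over $\hV$ supported in $\square_{2n}$. Then $\lambda$ maps $G$ into the finite free module $G'$ of tuples with entries in $\hV$, and the kernel of $\lambda|_G$ is $\hS_n$. Choose $\gamma_n$ so that $t^{\gamma_n}$ kills the torsion submodule of $G'/\lambda(G)$.

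Write $h=h'+h''$ with $h'\in G$ and $h''$ supported outside $\square_{2n}$. All coefficients of $h''$ are divisible by $t^N$. A term of $h''$ whose exponent satisfies $\|\alpha\|=2n+b$, where $b\geq1$, contributes to each entry of $\lambda(h'')$ an element of valuation at least
\[
2n+1+Nb-(2n+b)\geq N.
\]
Since $\lambda(h)=0$, we get $\lambda(h')=-\lambda(h'')=t^N\beta$ with $\beta\in G'$. The class of $\beta$ modulo $\lambda(G)$ is torsion, so $t^{\gamma_n}\beta=\lambda(g)$ for some $g\in G$. Then $h'-t^{N-\gamma_n}g$ lies in $\hS_n$ and is congruent to $h$ modulo $t^s$.
\end{proof}

\begin{theorem}\label{thm:splitting}
Let $0\neq c\in\hR$ and $s\geq1$. For all sufficiently large $q=p^e$ there is an additive map $\varphi\colon\hR\to\hR/\fb_s$ such that $\varphi(c)$ is a unit and
\[
\varphi(b^qf)=b\,\varphi(f)\qquad\text{for all }b,f\in\hR.
\]
\end{theorem}

\begin{proof}
Choose $d$ with $[c]_d\neq0$, and choose an integer $N\geq2$ with $N\geq s+\gamma_n$ for all $n<s$. Let $\sigma x^{i}y^{j}$ be a nonzero term of $[c]_d$. Apply Theorem~\ref{thm:theta} to $d$, $N$, and the Laurent polynomial $\sigma^{-1}x^{-i}y^{-j}$ to obtain $\theta$ and $C$. Since $[c]_d$ is supported in $\square_{2d}$, property (2) of $\theta$ shows that
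\begin{equation}\label{eq:constant}
\text{the coefficient of $x^0y^0$ in $\theta\,[c]_d$ is $1$.}
\end{equation}
Let $q$ be any power of $p$ with $q>2dN+C$. Note that $q>d$.

\begin{claim}\label{claim:lands}
Let $0\leq n<s$ and $g\in\hS_{d+qn}$. Then $h=\Phi_q(\theta g)$ has coefficients in $\hV$ and is congruent modulo $t^s$ to an element of $\hS_n$.
\end{claim}

\begin{proof}[Proof of claim]
The series $\theta g$ has level $qn$, so $h$ has level $n$ by Lemma~\ref{lem:Phi}(3). Fix $\alpha\in\Z^2$ and put $m=\max\{\|\alpha\|-2n,0\}$. Every $\beta$ in the support of $g$ satisfies $\|\beta\|\leq2d+2qn$, and hence $\|q\alpha-\beta\|\geq qm-2d$. The coefficients of $g$ lie in $\hV$, so
\[
v\big((\theta g)_{q\alpha}\big)=v\Big(\sum_\beta\theta_{q\alpha-\beta}\,g_\beta\Big)\geq N(qm-2d)-C>q(Nm-1).
\]
By Lemma~\ref{lem:Phi}(1) we get $v(h_\alpha)>Nm-1$. As $v$ takes integer values, $v(h_\alpha)\geq Nm$. This is \eqref{eq:decay}, and Lemma~\ref{lem:truncate} applies.
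\end{proof}

Let a bar denote reduction of coefficients modulo $t^s$. By Claim~\ref{claim:lands} and \eqref{eq:inclusion}, the formula
\[
\varphi(f)=\sum_{n=0}^{s-1}\overline{\Phi_q(\theta\,[f]_{d+qn})}\;z^n
\]
defines an additive map $\hR\to\hR/\fb_s$. Because $d<q$, for $b,f\in\hR$ we have
\[
[b^qf]_{d+qn}=\sum_{l=0}^n([b]_l)^q\,[f]_{d+q(n-l)}.
\]
Lemma~\ref{lem:Phi}(2) now gives $\varphi(b^qf)=b\varphi(f)$. The coefficient of $z^0$ in $\varphi(c)$ lies in $\hS_0/t^s\hS_0=\hV/t^s\hV$, and by \eqref{eq:constant} it equals $1$. So $\varphi(c)$ is a unit.
\end{proof}

The lower bound for $q$ in this proof depends on $s$. This is why the argument yields weak, and not strong, $F$-regularity.

\begin{corollary}\label{cor:weak}
For every $r\geq0$ the ring $\hR[[T_1,\ldots,T_r]]$ is weakly $F$-regular.
\end{corollary}

\begin{proof}
Let $\fa$ be an ideal primary to the maximal ideal, and choose $s$ with $\fb_s\subseteq\fa$. Suppose that $c\neq0$ and $cu^q\in\fa^{[q]}$ for all large $q$. Write $c=\sum_{\beta\in\N^r}c_\beta T^\beta$ and fix $\beta$ with $c_\beta\neq0$. Take a large $q$, exceeding all entries of $\beta$, and let $\varphi$ be the map which Theorem~\ref{thm:splitting} provides for $c_\beta$ and $s$. Define
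\[
\varphi'\colon\hR[[T_1,\ldots,T_r]]\to(\hR/\fb_s)[[T_1,\ldots,T_r]],\qquad
\sum_\gamma f_\gamma T^\gamma\mapsto\sum_\gamma\varphi(f_{\beta+q\gamma})T^\gamma.
\]
For $r=0$ this is just $\varphi$. Again $\varphi'(b^qf)=b\varphi'(f)$, and $\varphi'(c)$ is a unit. So $u\varphi'(c)=\varphi'(cu^q)$ lies in the image of $\fa$, and therefore $u\in\fa$. Now apply Lemma~\ref{lem:facts}(1).
\end{proof}

\subsection{An ideal which is not tightly closed}
Put $g_1=\eta+\rho^2(\eta)$ and $g_2=\rho(\eta)+\rho^3(\eta)$, and consider the homogeneous ideal
\[
I=(g_1z,\ g_2z)+\big(x^iy^jz\mid(i,j)\in\square_1\big)\subseteq S.
\]

\begin{theorem}\label{thm:notclosed}
There is an element $u\in S_2z^2$ such that $u\notin IR_P$ and $zu^q\in I^{[q]}S[1/t]$ for all $q=p^e$. In particular, $R_P$ is not weakly $F$-regular.
\end{theorem}

\begin{proof}
Write $S'=S[1/t]=\bigoplus S'_nz^n$, and let $S'_{n,m}$ be the $K$-vector space of elements of $S'_n$ supported in $\square_m$. Thus $S'_{n,2n}=S'_n$, and for $m\leq n$ the space $S'_{n,m}$ is spanned by all monomials with exponent in $\square_m$.

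Let $Y=\mathbb{P}^1_K\times\mathbb{P}^1_K$, with coordinates $x$ and $y$, and let $B\subseteq Y$ be the reduced complement of the torus. It is a cycle of four lines, which $\rho$ permutes cyclically, and $\omega_B\cong\cO_B$. The $\rho$-orbit of the point $(x,y)=(t,\infty)$ consists of four smooth points of $B$, one on each line. Let $Z$ be twice their sum, a Cartier divisor on $B$. For $n,m\in\Z$ put
\[
\cL_{n,m}=\cO_Y(mB)|_B\otimes\cO_B((n-m)Z).
\]
Then $\cL_{n,m}\otimes\cL_{n',m'}=\cL_{n+n',m+m'}$, and $\cL_{n,m}$ has degree $2n$ on each line. Serre duality and Riemann--Roch give
\begin{equation}\label{eq:cohomology}
H^1(B,\cL_{n,m})=0\quad\text{and}\quad\dim_KH^0(B,\cL_{n,m})=8n\qquad(n\geq1,\ m\in\Z).
\end{equation}

\begin{claim}\label{claim:restriction}
For $1\leq n\leq m\leq2n$, restriction to $B$ gives exact sequences, compatible with multiplication,
\[
0\to S'_{n,m-1}\to S'_{n,m}\to H^0(B,\cL_{n,m})\to0.
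\]
\end{claim}

\begin{proof}[Proof of claim]
The global sections of $\cO_Y(mB)$ are the Laurent polynomials over $K$ supported in $\square_m$. Such a section vanishes on $B$ exactly when it is supported in $\square_{m-1}$, and its restriction to the line $y=\infty$ is its $m$th row. If it has level $n$, then its restriction to $B$ vanishes along $(m-n)Z$, and so is a section of $\cL_{n,m}$. This proves everything except surjectivity. By Proposition~\ref{prop:S},
\[
\sum_{m=n}^{2n}\dim_K(S'_{n,m}/S'_{n,m-1})=(12n^2+4n+1)-(2n-1)^2=8n(n+1).
\]
Each of the $n+1$ summands is at most $8n$ by \eqref{eq:cohomology}. So each equals $8n$, and the restriction maps are onto.
\end{proof}

The rows of index $2$ of $g_1$ and $g_2$ are $x^{-2}(x-t)^2$ and $t^2(x-t)^2$. As sections of the degree $2$ bundle $\cL_{1,2}$ on the line $y=\infty$, they correspond to the polynomials $1$ and $t^2x^2$, and so have no common zero. Since $\rho$ interchanges $g_1$ and $g_2$, these two sections generate $\cL_{1,2}$ on all of $B$. In the same way $h_1=xy+x^{-1}y^{-1}$ and $h_2=\rho(h_1)$, whose rows of index $1$ are $x$ and $x^{-1}$, generate $\cL_{1,1}$. Note that $h_1z,h_2z\in I$.

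\begin{claim}\label{claim:containment}
For every $q=p^e$ we have $S'_{2q+1}z^{2q+1}\subseteq I^{[q]}S'$.
\end{claim}

\begin{proof}[Proof of claim]
Put $n=2q+1$. We show that $S'_{n,m}z^n\subseteq I^{[q]}S'$ for $n\leq m\leq2n$, by induction on $m$. A monomial with exponent in $\square_{2q+1}$ is the product of one of the four monomials $x^{\pm q}y^{\pm q}$ and a monomial with exponent in $\square_{q+1}$. The latter lies in $S_{q+1}$. This settles the case $m=n$.

Let $m>n$. If $m\leq3q+1$, put $b=1$ and $(f_1,f_2)=(h_1,h_2)$. Otherwise put $b=2$ and $(f_1,f_2)=(g_1,g_2)$. In both cases $q+1\leq m-bq\leq2(q+1)$, and $f_1^q,f_2^q$ generate $\cL_{q,bq}$. So there is an exact Koszul complex
\[
0\to\cL_{1,m-2bq}\to\cL_{q+1,m-bq}^{\oplus2}\xrightarrow{(f_1^q,\,f_2^q)}\cL_{n,m}\to0.
\]
By \eqref{eq:cohomology} the last map is onto on global sections. Given $f\in S'_{n,m}$, Claim~\ref{claim:restriction} therefore provides $a_1,a_2\in S'_{q+1,m-bq}$ with
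\[
f-a_1f_1^q-a_2f_2^q\in S'_{n,m-1}.
\]
The inductive hypothesis now gives $fz^n\in I^{[q]}S'$.
\end{proof}

It remains to examine $IS'$ in degree $2$. The product of an element of $S'_1$ and a monomial with exponent in $\square_1$ lies in $S'_{2,3}$. So under the surjection $S'_2\to H^0(B,\cL_{2,4})$, the degree $2$ part of $IS'$ maps into the image of
\[
H^0(B,\cL_{1,2})^{\oplus2}\xrightarrow{(g_1,\,g_2)}H^0(B,\cL_{2,4}).
\]
Both spaces have dimension $16$, and $(g_2,-g_1)$ is a nonzero element of the kernel. Hence this map is not onto, and there is some $u\in S_2z^2$ outside $IS'$. The proper homogeneous ideal $IS':_{S'}u$ is contained in $S'_+$, so $u\notin IR_P$. Finally, $zu^q$ has degree $2q+1$, so Claim~\ref{claim:containment} applies to it.
\end{proof}

\subsection{Main results}

\begin{proof}[Proof of Theorem~\ref{thmA}]
Put $r=n-4$, and let $R'$ be the localization of $R[T_1,\ldots,T_r]$ at $(\fm,T_1,\ldots,T_r)$. Its completion $\hR[[T_1,\ldots,T_r]]$ is weakly $F$-regular by Corollary~\ref{cor:weak}. So $R'$ is weakly $F$-regular by Lemma~\ref{lem:facts}(3).

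Let $A$ be either $R'$ or its completion. It is faithfully flat over $R$, so it has a prime $Q$ lying over $P$, and $R_P\to A_Q$ is faithfully flat. By Theorem~\ref{thm:notclosed} and Lemma~\ref{lem:facts}(3), the ring $A_Q$ is not weakly $F$-regular. Hence $A$ is not $F$-regular, and so it is not strongly $F$-regular.
\end{proof}

Observe that $IR$ is tightly closed while $IR[1/t]$ is not. Thus, in every prime characteristic, tight closure can fail to commute with inverting a single element.

For Theorem~\ref{thmB} we hide the prime $\hP$ in the formal fiber of a height one prime. The tool is the following case of the main theorem of \cite{CSWW}, in which the complete ring is a domain and a single prime is prescribed.

\begin{theorem}[\cite{CSWW}]\label{thm:CSWW}
Let $T$ be a complete local domain with prime subring $\mathbb{F}_p$, let $Q$ be a non-maximal prime of $T$, and let $0\neq z\in Q$. Suppose that:
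\begin{enumerate}
\item every associated prime of $T/zT$ is contained in $Q$;
\item if $a\in Q$ and $af=g$ for some nonzero $f,g\in\mathbb{F}_p[z]$, then $a\in zT$.
\end{enumerate}
Then there is a Noetherian local domain $A\subseteq T$ with completion $T$ such that $z\in A$ and $Q\cap A=zA$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thmB}]
We apply Theorem~\ref{thm:CSWW} to $\hR$, $\hP$, and $z$. With $\hS_{-1}=0$ we have
\[
\hR/z\hR=\prod_{n\geq0}\hS_n/\hS_{n-1}.
\]
The description of $\hS_{n-1}$ by level and support shows that each factor is torsion-free over $\hV$. An element $b\notin\hP$ has $[b]_0\neq0$, and looking at terms of lowest degree shows that $b$ is a nonzerodivisor on $\hR/z\hR$. This is condition (1). Every nonzero element of $\mathbb{F}_p[z]$ is a power of $z$ times a unit of $\hR$. So an element $a$ as in (2) is a unit times $z^m$ for some $m\in\Z$, and $a\in\hP$ forces $m\geq1$. This is condition (2). Let $A$ be the resulting local domain. It has dimension $4$.

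We show that $A_\fp$ is weakly $F$-regular for every prime $\fp$, so that $A$ is $F$-regular by Lemma~\ref{lem:facts}(2). If $\fp$ is maximal, this follows from Corollary~\ref{cor:weak} and Lemma~\ref{lem:facts}(3). If $\fp=zA$, then $A_\fp$ is a discrete valuation ring. Otherwise choose a prime $Q$ of $\hR$ lying over $\fp$. The only primes containing $\hP$ are $\hP$ and the maximal ideal, so $Q\not\supseteq\hP$. By Lemma~\ref{lem:Gorenstein} and Lemma~\ref{lem:facts}(4), the ring $\hR_Q$ is weakly $F$-regular. It is faithfully flat over $A_\fp$, so $A_\fp$ is weakly $F$-regular as well.

Suppose that the map $A\to F^e_*A$, $1\mapsto F^e_*z$, were pure for some $q=p^e$. For $b\in A$ and an ideal $J\subseteq A$, the containment $zb^q\in J^{[q]}$ would then imply $b\in J$. Take $I$ and $u$ as in Theorem~\ref{thm:notclosed}, and choose $m$ with $z(t^mu)^q\in I^{[q]}$. Fix $s\geq1$, and put $\fa=I\hR+\fb_s$ and $J=\fa\cap A$. Since $\fa$ is primary to the maximal ideal, $\fa=J\hR$, and some $b\in A$ is congruent to $t^mu$ modulo $\fa$. Then $zb^q\in\fa^{[q]}\cap A=J^{[q]}$. So $b\in J$, and $t^mu\in I\hR+\fb_s$. As $s$ is arbitrary, $t^mu\in I\hR\cap R=IR$. This contradicts $u\notin IR_P$. Hence $A$ is not strongly $F$-regular.
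\end{proof}

The ring $A$ is not excellent, since $A_{zA}$ is regular and $\hR_{\hP}$ is not.

\section{Test ideals, $F$-signature, and splinters}\label{sec:consequences}

In this section $k$ is $F$-finite, and therefore so are $R$, $\hR$, and $R_P$.

\begin{proof}[Proof of Theorem~\ref{thmC}]
(1) The finitistic test ideal of a complete local domain is the unit ideal exactly when the ring is weakly $F$-regular. The test ideal is the unit ideal exactly when the ring is strongly $F$-regular; see \cite[Section~2.1]{AP} for both statements. We have shown that $\hR$ has the first property and lacks the second.

(2) An $F$-finite local domain has positive $F$-signature if and only if it is strongly $F$-regular \cite{AL03}, so $s(R)=0$. In a complete local domain, two ideals $I\subseteq J$ primary to the maximal ideal have the same Hilbert-Kunz multiplicity only if $J\subseteq I^*$ \cite[Theorem~8.17]{HH90}. Hilbert-Kunz multiplicities are unchanged by completion, and $\hR$ is weakly $F$-regular. Hence $\e(I)>\e(J)$ for all $\fm$-primary ideals $I\subsetneq J$ of $R$.

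(3) Weakly $F$-regular rings are splinters \cite[Section~5]{HH94b}, so $R$ is a splinter. This property localizes. Indeed, let $R_P\subseteq E$ be a module-finite extension. To split it we may replace $E$ by its quotient by a prime lying over zero. After scaling, we may choose algebra generators of $E$ which are integral over $R$. They generate a module-finite extension $E'$ of $R$ with $E'_P=E$, and a splitting of $R\subseteq E'$ localizes to a splitting of $R_P\subseteq E$. So $R_P$ is a splinter, and it is not weakly $F$-regular by Theorem~\ref{thm:notclosed}.
\end{proof}

There is a projective version of the splinter problem, recorded for instance in \cite{Via26}. It has a negative answer already for surfaces.

\begin{corollary}
The normal projective surface $X=\Proj(S[1/t])$ over $k(t)$ is not globally $F$-regular, but $\cO_X\to f_*\cO_{X'}$ splits for every finite surjective morphism $f\colon X'\to X$.
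\end{corollary}

\begin{proof}
The graded ring $S'=S[1/t]$ is normal, because its localization $R_P$ at the irrelevant ideal is normal. So $S'$ is the section ring of $\cO_X(1)$. Section rings of ample line bundles on globally $F$-regular projective varieties are strongly $F$-regular \cite[Proposition~5.3]{SS10}. Hence $X$ is not globally $F$-regular.

For the splitting we may assume that $X'$ is integral. Then $E=\bigoplus_{n\geq0}H^0(X',f^*\cO_X(n))$ is a module-finite graded extension of $S'$. The image of evaluation at $1$, $\Hom_{S'}(E,S')\to S'$, is a homogeneous ideal. It is not contained in $S'_+$, because $R_P$ is a splinter. So $S'\subseteq E$ has a splitting of degree zero, and passing to sheaves splits $\cO_X\to f_*\cO_{X'}$.
\end{proof}

\section{Questions}\label{sec:questions}

The proof of Theorem~\ref{thmB} depends on a bad formal fiber, so it says nothing about the following remaining part of the original problem.

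\begin{question}
Is every excellent $F$-regular ring strongly $F$-regular?
\end{question}

By \cite[Theorem~B]{AHP}, a counterexample of least dimension would have a strongly $F$-regular localization whose anti-canonical algebra is not Noetherian. Such rings are conjectured in \cite{AHP} not to exist.

In our example the $t$-adic valuation is essential, and we obtain weak $F$-regularity at only one closed point of the curve defined by $P$. Over a large field this cannot happen at all closed points, by \cite[Theorem~8.1]{HH94a}.

\begin{question}
Is every weakly $F$-regular algebra of finite type over a finite field $F$-regular?
\end{question}

Finally, the ring of Theorem~\ref{thmC}(2) has $F$-signature zero. The problem of Watanabe and Yoshida is still meaningful for rings of positive $F$-signature, where \cite[Theorem~C]{AP} gives a partial answer.

\begin{question}
Does every $F$-finite strongly $F$-regular local ring $A$ have ideals $I\subsetneq J$ of finite colength with $s(A)=\e(I)-\e(J)$?
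\end{question}

\end{document}
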